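\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{Partial regularity of Skyrme and Faddeev minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a Riemannian $3$-manifold and $F$ a compact Riemannian manifold. The Skyrme energy of a map $u:M\to F$ is a weighted sum of the squared $L^2$ norms of the minors of $du$. It can be viewed as the mass of the graph of $u$, with a penalty on steep tangent planes.
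\begin{thm*}
Every local minimizer of the Skyrme energy is smooth on an open subset of $M$ of full measure, and is continuous outside a set of Hausdorff dimension at most one. In particular, minimizing Skyrme solitons and Faddeev knots in $\R^3$ are real-analytic outside a compact set of measure zero.
\end{thm*}
\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification:} 49N60, 49Q20, 58E15, 35J50.

\section*{Introduction}

The energy
\begin{equation}\label{eq:skyrme}
\cF(u):=\int_M\Big(a|du|^2+b|\Lambda^2du|^2+c|\Lambda^3du|^2+V(u)\Big),\qquad a,b>0,\quad c\ge0,
\end{equation}
of a map $u$ from a Riemannian $3$-manifold $M$ to a Riemannian manifold $F$ goes back to T.~H.~R.~Skyrme \cite{Skyrme}. He took $M=\R^3$, $F=S^3$, $c=0$ and $V=0$, and proposed the minimizers of given degree as models of nuclei. The same energy with $F=S^2$ is the model of L.~Faddeev, whose solitons are knots classified by the Hopf invariant \cite{FN}. By the work of Esteban \cite{Esteban} and of Lin and Yang \cite{LY}, minimizers among all maps of finite energy exist for degree $\pm1$ and for infinitely many values of the Hopf invariant.

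The regularity of these minimizers has remained open; see \cite{Lieb,LY2} for accounts of the analytic problems of the two models. We know of no earlier proof that they are continuous on any open set. The integrand is bounded below by a multiple of $|du|^2$, but above only by $|du|^4$ or $|du|^6$. The partial regularity theorem of Evans \cite{Evans}, and its version for maps into manifolds due to Hopper \cite{Hopper}, require the two exponents to agree. The theory of quasiconvex integrands with unequal exponents \cite{GK} would require the upper one to be less than $3$.

The closest earlier work concerns polyconvex integrals of maps into Euclidean space. Fusco and Hutchinson \cite{FH} proved partial regularity in dimension three for integrands such as $|du|^2+|du|^p+|\Lambda^2du|^p+|\Lambda^3du|^p$ with $p>2$; see also \cite{EM,Hamburger,Passarelli}. Carozza and Passarelli di Napoli \cite{CP} treated $|du|^2$ together with smaller exponents on the higher minors, and considered limiting exponents for weak local minimizers. Local boundedness was obtained in \cite{CLM}, under a splitting structure and restrictions on the exponents.

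The energy (\ref{eq:skyrme}) is a borderline case. If $w$ is the rescaled deviation of $u$ from an affine map, cutting off $w$ produces the error $\int|w|^2|dw|^2$. When $p>2$, the map $w$ is bounded on almost every sphere and this error can be absorbed. When $p=2$, the graph may carry long thin spikes which cross every sphere. Compactness of $F$ does not help, since at scale $r$ the rescaled fiber has diameter of order $1/r$.

Our approach has parallels with the plan by which Johnson and Smith \cite{JS}, building on Bombieri \cite{Bombieri}, study mass-minimizing sections of bundles with compact fiber. They place the fiber in a vector space and keep the minimizing current close to a graph by a penalty on its tangent planes. They then use a height bound, a comparison with a homotopy of a slice, and a squash-deformation to obtain regularity over an open dense subset of the base. We take from \cite{JS} the idea of looking at the graph and its height, but use none of its statements. The height bound there comes from monotonicity of mass, and no such formula is available for (\ref{eq:skyrme}).

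What replaces it is a way of retracting the spikes of a slice along themselves. The spikes have very small area, so they lie near a tree, and motion along a tree creates no $2\times2$ minors. That a surface of small area is close to a one-dimensional complex built from level sets is an idea of Gromov \cite{Gromov}; Wenger and Young \cite{WY} factor maps of zero area through trees. The new point is that the tree can be reached by maps which are locally Lipschitz functions of $w$, so that the minors are controlled pointwise. The use of a thin shell is modeled on Luckhaus \cite{Luckhaus}, the resulting energy inequality on Hardt, Kinderlehrer and Lin \cite{HKL}, and the compactness argument on \cite{Evans}.

We do not prove that the singular set is empty. For strongly polyconvex functionals in general it need not be \cite{GT}. Our main result is this:

\begin{thm}\label{thm:main}
Let $F$ be a compact Riemannian manifold without boundary, or a Euclidean space. Let $V$ be smooth, with $V$ and $dV$ bounded.
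\begin{enumerate}
\item Every local minimizer of (\ref{eq:skyrme}) is $C^\infty$ on an open subset of $M$ whose complement has measure zero.
\item Every local minimizer is locally bounded, and has a representative which is continuous at each point outside a set of Hausdorff dimension at most $1$.
\item Let $M=\R^3$ and $V\ge0$. Suppose that $u$ minimizes $\cF$ among finite-energy maps into $S^3$ of given degree, or among finite-energy maps into $S^2$ of given Hopf invariant. Then $u$ is a local minimizer, and is smooth outside a compact set of measure zero. It is real-analytic there if $V$ is.
\end{enumerate}
\end{thm}

\section{Definitions}

Embed $F$ isometrically in some $\R^k$, with $F=\R^k$ in the Euclidean case. Fix a smooth map $\Pi:\R^k\to\R^k$, with bounded first and second derivatives, which is the nearest-point projection onto $F$ on a uniform neighborhood of $F$. For $y\in F$, $d\Pi(y)$ is the orthogonal projection onto $T_yF$.

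We write $B(x,r)$ for a ball in $\R^3$, $B_r:=B(0,r)$, and $S$ for the unit sphere. For a linear map $P$, the entries of $\Lambda^iP$ are the $i\times i$ minors of $P$. The Hilbert--Schmidt norm is $|P|$ and the operator norm is $\|P\|$. Set $\kappa:=1$ if $c>0$ and $\kappa:=0$ if $c=0$, and
\[
e(P):=|P|^2+|\Lambda^2P|^2+\kappa|\Lambda^3P|^2 .
\]
Expansion of the minors shows that, for $|A|,|Y|,|Y'|\le L$,
\begin{equation}\label{eq:e}
e(YP+A)\le C_L\big(e(P)+|A|^2\big),\qquad e(PY')\le C_L\,e(P).
\end{equation}

\begin{defn}
A map $u\in W^{1,2}(\Omega;\R^k)$ has \emph{finite energy} if $e(du)\in L^1(\Omega)$. A finite-energy map $u:\Omega\to F$ is a \emph{minimizer in} $\Omega$ if its energy over $\Omega$ does not exceed that of any finite-energy map into $F$ which agrees with it outside a compact subset of $\Omega$. A \emph{local minimizer} is a map which is a minimizer in some neighborhood of each point.
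\end{defn}

Until the last section $\Omega\subset\R^3$ is a coordinate ball, in which
\begin{equation}\label{eq:local}
\cF(u)=\int_\Omega\big(W(x,du)+V(x,u)\big)\,dx .
\end{equation}
Here $W$ and $V$ are smooth up to $\partial\Omega$, and $V$ and its first derivatives are bounded. Constants $C$ may depend on $W$, $V$ and $F$, but never on $u$.

\section{Penalty integrands}

Let $\overrightarrow{T}$ be the unit tangent $3$-vector of the graph of $u$, and $\mathbf e$ the horizontal unit $3$-vector. When $\kappa=1$, the area formula gives
\[
\int_\Omega\big(1+e(du)\big)\,dx=\int_{\mathrm{graph}(u)}\frac{d\mathcal H^3}{\langle\overrightarrow{T},\mathbf e\rangle}.
\]
So the energy is a mass, with a penalty which becomes infinite as the tangent plane turns vertical. The ellipticity that we need takes the following form.

\begin{defn}
A smooth integrand $W$ is \emph{admissible} if there are $C,\gamma>0$ such that
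\begin{equation}\label{eq:growth}
e(P)/C-C\le W(x,P)\le C(1+e(P)),\qquad |W_x(x,P)|\le C(1+e(P)),
\end{equation}
and such that, for all $x$ and $A$ and every compactly supported $\phi:\R^3\to\R^k$ of finite energy,
\begin{equation}\label{eq:elliptic}
\int_{\R^3}\big(W(x,A+d\phi(X))-W(x,A)\big)\,dX\ge\gamma\int_{\R^3}|d\phi|^2\,dX .
\end{equation}
\end{defn}

Part 1 of Theorem \ref{thm:main} will be proved for every admissible integrand.

\begin{prop}\label{prop:skyrme}
The integrand $W$ of (\ref{eq:skyrme}) is admissible. Moreover $e(P)/C\le W(x,P)\le Ce(P)$, and $W(x,YP)\le\|Y\|^2W(x,P)$ whenever $\|Y\|\le1$.
\end{prop}

\begin{proof}
Everything except (\ref{eq:elliptic}) is immediate from (\ref{eq:skyrme}). All minors of $d\phi$ have integral zero. For orders one and two this holds for every compactly supported $W^{1,2}$ map. For order three, the form $d\phi^j\wedge d\phi^l$ is closed and lies in $L^2$, so $\int d\phi^i\wedge d\phi^j\wedge d\phi^l=0$ by approximation of $\phi^i$ in $W^{1,2}$.

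Now $W(x,P)=q(\mathbf m(P))$, where $\mathbf m(P)$ is the list of minors of $P$ and $q$ is a nonnegative quadratic form which dominates $\gamma$ times the squared norm of the minors of order one. The difference $m:=\mathbf m(A+d\phi)-\mathbf m(A)$ is a linear function of the minors of $d\phi$, so $\int m=0$. Hence the left side of (\ref{eq:elliptic}) equals $\int q(m)\ge\gamma\int|d\phi|^2$.
\end{proof}

\begin{lem}\label{lem:W}
Let $W$ be admissible and $L>0$. The following hold, with constants depending on $L$.
\begin{enumerate}
\item $W$ satisfies the strict Legendre--Hadamard condition. On $\{|Y|,|A|\le L\}$, the function $(Y,A)\mapsto W(x,YP+A)$ has Lipschitz constant at most $C(1+e(P))$.
\item For $|A|\le L$ set $G(P):=W(x,A+P)-W(x,A)-W_P(x,A):P$. Then $|G|\le Ce$, and $\int e(d\phi)\le C\int G(d\phi)$ for all $\phi$ as in (\ref{eq:elliptic}).
\end{enumerate}
\end{lem}

\begin{proof}
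The Legendre--Hadamard condition follows from the second variation of (\ref{eq:elliptic}) at $\phi=0$. Thus $W(x,\cdot)$ is convex along rank-one lines, and $W(x,YP+A)$ is convex in each entry of $Y$ and $A$. By (\ref{eq:e}) it is bounded by $C(1+e(P))$ on $\{|Y|,|A|\le L+1\}$. This bounds its partial derivatives on the smaller set.

For part 2, we have $e(P)/C-C|P|^2\le G(P)$ and $|G(P)|\le Ce(P)$. These follow from Taylor's theorem if $|P|\le1$, and from (\ref{eq:e}) and (\ref{eq:growth}) otherwise. Integrate the first inequality and use $\gamma\int|d\phi|^2\le\int G(d\phi)$.
\end{proof}

\section{Homotopies of slices}

The following proposition removes the part of a slice which lies far above a given height. It does so in a very short time, at a cost proportional to that time.

\begin{prop}[Pruning]\label{prop:prune}
There are $c_0,C>0$, depending only on $k$, with the following property. Let $w\in W^{1,2}(S;\R^k)$ take its values in a closed set $Z$. Let $h\ge0$, $\Theta>0$ and $0<s\le\min(\delta,1)$, and suppose that
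\begin{equation}\label{eq:prune}
|\{|w|\le h\}|\ge\tfrac34|S|,\qquad
\int_{\{|w|>h\}}|dw|^2\le\Theta,\qquad
\Big(1+\int_S|\Lambda^2dw|^2\Big)\exp\Big(-\frac{\delta^2}{\Theta}\Big)\le c_0s^4 .
\end{equation}
Then there is a homotopy $H\in W^{1,2}(S\times(0,s);\R^k)$, with traces $w$ at $t=0$ and $w^*$ at $t=s$, such that
\begin{enumerate}
\item $\int_{S\times(0,s)}e(dH)\le Cs\int_Se(dw)$;
\item $|w^*|\le h+4\delta$, $\ dw^*=Y\,dw$ with $\|Y\|\le3$, and $\int_S|w^*-w|^2\le Cs^2\int_S|dw|^2$;
\item $\dist(H,Z)\le6s$ almost everywhere.
\end{enumerate}
\end{prop}

The proof depends on two lemmas. The Moser--Trudinger inequality \cite{Moser} says that $\int_S\exp(4\pi(\zeta-\bar\zeta)^2/\mu)\le C$ if $\int_S|d\zeta|^2\le\mu$, where $\bar\zeta$ is the mean of $\zeta$. If $\zeta$ vanishes on a third of $S$, then $|\bar\zeta|\le C\sqrt\mu$. So there is an absolute constant $C_1$ for which such a function satisfies
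\begin{equation}\label{eq:moser}
|\{\zeta\ge1\}|\le\alpha:=C_1\exp(-2\pi/\mu).
\end{equation}

\begin{lem}\label{lem:discs}
Let $\zeta:S\to[0,1]$ be Lipschitz and vanish on two thirds of $S$. Suppose that $\int_S|d\zeta|^2\le\mu$ and $\alpha\le1$. Then any finite family of disjoint smooth Jordan curves in $\{\zeta=1\}$ is covered by disjoint closed discs of total area at most $\alpha$, each bounded by a curve of the family.
\end{lem}

\begin{proof}
For each curve, $\zeta$ vanishes on a set of area at least $|S|/3$ on one of its two sides. Replacing $\zeta$ by $1$ on the other side does not increase the Dirichlet integral. By (\ref{eq:moser}) that other side, which we call the inside, has area at most $\alpha$. Two insides cannot cover $S$, so they are nested or disjoint.

Add the maximal insides one at a time. If the union so far has area at most $\alpha$, the next union has area at most $2\alpha\le|S|/3$. After we replace $\zeta$ by $1$ on that union, $\zeta$ still vanishes on a third of $S$. By (\ref{eq:moser}) the new union again has area at most $\alpha$.
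\end{proof}

\begin{lem}\label{lem:tree}
Let $w:S\to\R^k$ be smooth and $0<s\le\delta$. Let $\zeta$ and $\alpha$ be as in Lemma \ref{lem:discs}, with $\zeta=1$ wherever $|w|\ge h+\delta$. Suppose that $\int_U|\Lambda^2dw|<s^2$ whenever $|U|\le\alpha$. Then there are a set $U_0$ with $|U_0|\le\alpha$, a Lipschitz function $f\ge0$ on $S$, and a Lipschitz homotopy $T_\lambda:S\to\R^k$, $0\le\lambda\le1$, such that
\begin{enumerate}
\item $T_\lambda=w$ and $f=0$ outside $U_0$;
\item $|T_1-w|\le6s$, $\ |T_0|\le h+4\delta$, and $\dist(T_\lambda,w(S))\le6s$;
\item $dT_\lambda=Y\,dw$ with $\|Y\|\le3$;
\item $\partial_\lambda T_\lambda\wedge dT_\lambda(\tau)=0$ for all tangent vectors $\tau$ of $S$, $\ |\partial_\lambda T_\lambda|\le3f$, and $|df|\le|dw|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p\in\R^k$ and $g:=|w-p|$. Where $g>0$, we have $dg=\langle\nu,dw\rangle$ for a unit vector $\nu$, so that $|dg\wedge dw|\le|\Lambda^2dw|$. If $|U|\le\alpha$, the coarea formula gives
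\[
\int_0^\infty\int_{U\cap\{g=t\}}|\partial_\tau w|\,d\mathcal H^1\,dt=\int_U|dg\wedge dw|<s^2,
\]
where $\tau$ is the unit tangent of the level set. Hence every interval of length $s$ in $(0,\infty)$ contains a regular value $t$ for which the image under $w$ of $U\cap\{g=t\}$ has length less than $s$. Call such a level \emph{short}.

\emph{The discs.} Take $p=0$ and $U=\{\zeta=1\}$, and choose a short level $t_0\in(h+\delta,h+\delta+s)$. Apply Lemma \ref{lem:discs} to the curves which make up $\{|w|=t_0\}$. The resulting discs form the first generation, and $U_0$ is their union. The set $S\setminus U_0$ is connected, misses the level set, and meets $\{\zeta=0\}$. So $|w|<t_0$ there.

Suppose that $D\subset U_0$ is a disc of generation $i$, with $w(\partial D)$ of length less than $s$. Choose $p_D\in w(\partial D)$ and set $g_D:=|w-p_D|$, so that $g_D<s$ on $\partial D$. Choose a short level $t_D\in(2s,3s)$ of $g_D$ in $D$. This level set consists of finitely many disjoint Jordan curves in the interior of $D$. The maximal subdiscs of $D$ which they bound are the \emph{children} of $D$, and belong to generation $i+1$.

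The \emph{core} of $D$ is $D$ with its children removed. It is connected and contains $\partial D$, so $g_D<3s$ on it. For each child $D'$, we have $g_D>2s$ on $\partial D'$ and $|p_{D'}-p_D|<3s$. The map $w$ moves by at least $s$ along any path from $\partial D'$ to $\partial D$. Since $w$ is Lipschitz, there are only finitely many generations.

\emph{The homotopy.} Let $\vartheta(t):=\min((t-s)^+,s)$. Set $f:=0$ outside $U_0$, and
\[
f:=(i-1)s+\vartheta(g_D)\quad\text{on the core of a disc $D$ of generation $i$.}
\]
This equals $(i-1)s$ on $\partial D$ and $is$ on the boundaries of the children. So $f$ is Lipschitz, and $df=\vartheta'(g_D)\langle\nu,dw\rangle$ on the core of $D$.

Let $D_1\supset\dots\supset D_i=D$ be the discs of generations $1,\dots,i$ containing $D$. Let $\Gamma_D:[0,is]\to\R^k$ be the piecewise linear path with $\Gamma_D(0)=p_{D_1}$ and $\Gamma_D(ls)=p_{D_l}$ for $1\le l\le i$. It is $3$-Lipschitz, and the path of each child extends it. Define
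\[
T_\lambda:=\begin{cases}
w&\text{outside }U_0,\\
p_D+\big(1-\vartheta(g_D)/s\big)(w-p_D)&\text{on the core of a disc $D$ of generation }1,\\
\Gamma_D(\lambda f)&\text{on the core of a disc $D$ of later generation.}
\end{cases}
\]
These definitions agree on the boundaries of all discs, so $T$ is Lipschitz, and property 1 holds.

On the core of $D=D_i$ with $i\ge2$, the point $T_1$ lies on the segment from $p_{D_{i-1}}$ to $p_D$, so $|T_1-w|\le6s$. On a core of the first generation, $|T_1-w|\le3s$. On all of $D_1$ we have $|T_0-p_{D_1}|\le2s$, so $|T_0|\le t_0+2s\le h+4\delta$. Each path $\Gamma_D$ stays within $3s$ of $w(S)$. This proves property 2.

In the first two cases of the definition, $T_\lambda$ is independent of $\lambda$ and is a $2$-Lipschitz function of $w$. In the third,
\[
dT_\lambda=\lambda\,\Gamma_D'\otimes df,\qquad\partial_\lambda T_\lambda=f\,\Gamma_D' ,
\]
so that all partial derivatives are parallel to $\Gamma_D'$. Properties 3 and 4 follow.
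\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prune}]
Set $c_0:=1/(2C_1)$ and $\mu:=2\pi\Theta/\delta^2$. By (\ref{eq:prune}), the number $\alpha$ of (\ref{eq:moser}) satisfies
\begin{equation}\label{eq:alpha}
\alpha\Big(1+\int_S|\Lambda^2dw|^2\Big)\le s^4/2 .
\end{equation}
Let $w_j$ be the mollification of $w$ at scale $1/j$. Then $w_j\to w$ in $W^{1,2}$, and so $\Lambda^2dw_j\to\Lambda^2dw$ in $L^1$. Because $S$ has dimension two, the Poincar\'e inequality on small discs gives $\dist(w_j,Z)\to0$ uniformly.

Choose a smooth $\theta:\R\to[0,1]$ which is $0$ below $h+\delta/3$ and $1$ above $h+\delta$, with $|\theta'|\le2/\delta$. For large $j$, the function $\zeta:=\theta(|w_j|)$ satisfies the hypotheses of Lemma \ref{lem:discs}, since $4\Theta/\delta^2<\mu$. By (\ref{eq:alpha}) and the Schwarz inequality, $\int_U|\Lambda^2dw_j|<s^2$ for large $j$ and all $U$ with $|U|\le\alpha$. So Lemma \ref{lem:tree} applies to $w_j$. With the resulting $T$ and $f$, set
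\[
H_j(\cdot,t):=\begin{cases}
w_j+(2t/s)(T_1-w_j),&0\le t\le s/2,\\
T_{2-2t/s},&s/2\le t\le s.
\end{cases}
\]
Write $d_S$ for the derivative along $S$. Then $d_SH_j=Y_j\,dw_j$ with $\|Y_j\|\le3$. On the first half of the cylinder $|\partial_tH_j|\le12$, and on the second half $\partial_tH_j\wedge d_SH_j=0$.

If $\phi$ vanishes outside $U_0$, the H\"older and Sobolev inequalities give $\|\phi\|_2\le\alpha^{1/4}\|\phi\|_4\le Cs\|d\phi\|_2$. Applying this to $T_1-w_j$ and to $f$, we obtain
\begin{equation}\label{eq:time}
\int_{S\times(0,s)}|\partial_tH_j|^2\le\frac Cs\int_S\big(|T_1-w_j|^2+f^2\big)\le Cs\int_S|dw_j|^2 .
\end{equation}
Pass to a subsequence for which $H_j\rightharpoonup H$ in $W^{1,2}$ and $Y_j\to Y$ weakly$^*$ in $L^\infty$. Since $dw_j\to dw$ strongly, $d_SH=Y\,dw$. The same argument applies to the traces at $t=s$. The uniform bounds pass to the limit, as does (\ref{eq:time}). This gives conclusions 2 and 3.

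On the first half, $|\partial_tH|\le12$, so (\ref{eq:e}) gives
\begin{equation}\label{eq:eH}
e(dH)\le C\big(e(dw)+|\partial_tH|^2\big).
\end{equation}
On the second half $\partial_tH\wedge d_SH=0$, because $2\times2$ minors converge as distributions under weak convergence in $W^{1,2}$. There $\Lambda^3dH=0$ and $|\Lambda^2dH|=|\Lambda^2d_SH|\le9|\Lambda^2dw|$, so (\ref{eq:eH}) holds again. Conclusion 1 follows from (\ref{eq:time}) and (\ref{eq:eH}).
\end{proof}

\section{Height bound}

In this section $W$ is the integrand of (\ref{eq:skyrme}), and $\osc$ denotes essential oscillation.

\begin{prop}\label{prop:height}
Let $u$ be a minimizer in $\Omega$, and let $B(x_0,r)\subset\Omega$ with $r\le1$. Then
\[
\Big(\osc_{B(x_0,r/2)}u\Big)^2\le C\Big(r^2+\frac1r\int_{B(x_0,r)}|du|^2\Big)\log\Big(2+\frac1{r^3}\int_{B(x_0,r)}e(du)\Big).
\]
\end{prop}

\begin{proof}
Set $w(X):=(u(x_0+rX)-y_0)/r$, where $y_0\in F$ is a point nearest to the mean of $u$ on $B(x_0,r)$. Then $w$ takes values in $F_r:=(F-y_0)/r$. Let $\Pi_r$ be the corresponding rescaling of $\Pi$. Put
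\[
I:=1+\int_{B_1}|dw|^2,\qquad E:=2+\int_{B_1}e(dw),\qquad K^2:=NI\log E,
\]
where $N$ is a large constant to be fixed. We show that $|w|\le2K$ on $B_{1/2}$, which is the assertion. If $F$ is compact we may assume that $rK$ is less than a small constant depending on $F$, since otherwise $\osc u\le\operatorname{diam}F\le CrK$.

By the Poincar\'e and trace inequalities, the integrals of $|w|^2$ over $B_1$ and over $\partial B_\rho$, $1/2\le\rho\le1$, are at most $CI$. So on each of these sets, $|w|\le K$ outside a subset of measure at most $C/N$.

We use an iteration of De Giorgi's type. Define
\[
h_i:=K(2-2^{-i}),\qquad\delta_i:=\frac{h_{i+1}-h_i}8,\qquad\rho_i:=\frac12+2^{-i-1},\qquad\mu_i:=\frac{32^{-i}}{N\log E},
\]
\[
m_i:=K^{-2}\int_{B_{\rho_i}\cap\{|w|>h_i\}}|dw|^2 .
\]
Then $m_0\le\mu_0$. Assuming $m_i\le\mu_i$, we prove $m_{i+1}\le\mu_{i+1}$.

\emph{The slice.} Choose $\rho\in(\rho_{i+1},\rho_i)$ so that the slice $w_\rho(\xi):=w(\rho\xi)$ belongs to $W^{1,2}(S)$ and
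\[
\int_{\{|w_\rho|>h_i\}}|dw_\rho|^2\le\Theta:=C2^iK^2\mu_i,\qquad\int_Se(dw_\rho)\le C2^iE .
\]
Then $\exp(-\delta_i^2/\Theta)=s^8$, where $s:=E^{-c_14^iN}$ and $c_1>0$ is a fixed constant. Since $E\ge2$, for any given $C'$ we have
\begin{equation}\label{eq:ssmall}
C'4^iEs\le\mu_{i+1}\le1
\end{equation}
once $N$ is large, independently of $i$ and $E$. In particular $6s\le\delta_i$, $s\le1/10$, and (\ref{eq:prune}) holds for $w_\rho$ with $h=h_i$ and $\delta=\delta_i$. Let $H$ be the homotopy of Proposition \ref{prop:prune}, with $Z=F_r$. The homotopy $\widehat H:=\Pi_r\circ H$ takes values in $F_r$, and its final value has norm at most $h':=h_i+5\delta_i$.

\emph{The contraction.} Let $R_0$ be the radial map of $\R^k$ which is the identity for $|y|\le h'$, and which sends a point of norm $t\ge h'$ to a point of norm $(3h'-t)^+/2$. For $h'<t=|y|<3h'$,
\[
\|dR_0(y)\|\le1-\frac{t-h'}{4h'},\qquad|R_0(y)-y|=\frac32(t-h').
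\]
If also $y\in F_r$, then $\|d\Pi_r(R_0(y))\|\le1+(t-h')/(8h')$. For compact $F$ this is because the left side is at most $1+Cr(t-h')$ and $rK$ is small; for $F=\R^k$ it is trivial. Thus $R:=\Pi_r\circ R_0$ maps $F_r$ to itself, is the identity for $|y|\le h'$, is constant for $|y|\ge3h'$, and has $\|dR\|\le1-(t-h')/(8h')$ in between. In particular $\|dR\|\le1-2^{-i}/C$ where $|y|>h_{i+1}$. Writing $x=x_0+rX$, we get from Proposition \ref{prop:skyrme} that
\begin{equation}\label{eq:gain}
\int_{B_\rho}\big(W(x,dw)-W(x,d(R\circ w))\big)\,dX\ge2^{-i}K^2m_{i+1}/C .
\end{equation}

\emph{The comparison.} For $X=t\xi$ with $\xi\in S$, set
\[
v(X):=\begin{cases}
\widehat H(\xi,\rho-t),&\rho-s<t<\rho,\\
R\big(\widehat H(\xi,t-\rho+2s)\big),&\rho-2s<t<\rho-s,\\
R\big(w(\rho X/(\rho-2s))\big),&t<\rho-2s.
\end{cases}
\]
The traces match, because $R$ fixes the final value of $\widehat H$. Also $v=w$ on $\partial B_\rho$. The two shells contribute at most $C2^iEs$ to the energy, and the dilation in the last line changes the energy of $R\circ w$ by at most $CEs$. The potential energies of $w$ and $R\circ w$ differ by at most
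\[
C\,|B_\rho\cap\{|w|>h'\}|\le C\big(K^2\mu_i/\delta_i^2\big)^3\le C(4^i\mu_i)^3 .
\]
Here we applied the Sobolev--Poincar\'e inequality to $(|w|-h_i)^+$, which vanishes on half of $B_{\rho_i}$. Since $K\ge1$, minimality and (\ref{eq:gain}) yield
\[
m_{i+1}\le C4^iEs+C2^{7i}\mu_i^3\le C4^iEs+C\mu_0^2\,\mu_{i+1}.
\]
For large $N$ this is at most $\mu_{i+1}$, by (\ref{eq:ssmall}).

Letting $i\to\infty$, we find that $(|w|-2K)^+$ is constant on $B_{1/2}$. It vanishes on a set of positive measure, so it is zero.
\end{proof}

\begin{cor}
Part 2 of Theorem \ref{thm:main} holds.
\end{cor}

\begin{proof}
Local boundedness is contained in Proposition \ref{prop:height}. Choose a representative for which $u(x)$ lies in the essential range of $u$ on every ball about $x$. It is continuous at $x$ whenever $\osc_{B(x,r)}u\to0$. By Proposition \ref{prop:height}, this is the case if $r^{-1-\sigma}\int_{B(x,r)}|du|^2\to0$ for some $\sigma>0$. For each $\sigma\in(0,2)$, that condition holds outside a set of $\mathcal H^{1+\sigma}$-measure zero \cite[Section 2.4.3]{EG}.
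\end{proof}

\section{Comparison estimate}

In this section and the next two, $W$ is any admissible integrand. Given a ball $B(x_0,r)\subset\Omega$ and an affine map $\ell(x)=y_0+A(x-x_0)$, the \emph{deviation} of $u$ from $\ell$ is
\[
w(X):=\frac{(u-\ell)(x_0+rX)}r,\qquad X\in B_1 .
\]
Since $u$ takes values in $F$, we have $du=d\Pi(u)\,du$. Hence, for $|A|\le L$,
\begin{equation}\label{eq:tangent}
\big|(\Id-d\Pi(y_0))(A+dw)\big|\le C_L\,r(1+|w|)(1+|dw|).
\end{equation}

\begin{lem}\label{lem:comparison}
For every $L$ there is a constant $C$ with the following property. For each $s\in(0,1/10]$ there is an $\epsilon>0$ such that, if $u$ is a minimizer in $\Omega$, $|A|\le L$ and $r+\int_{B_1}(|w|^2+e(dw))\le\epsilon$, then
\[
\int_{B_{1/2}}e(dw)\le C\Big(s\int_{B_1}e(dw)+\frac1s\int_{B_1}|w|^2+r\Big).
\]
\end{lem}

\begin{proof}
Let $\mathcal R$ be the expression in parentheses. Taking $\epsilon\le s$, we have $\mathcal R\le1$. Choose $\rho\in(1/2,3/4)$ so that the slice $w_\rho$ belongs to $W^{1,2}(S)$ and
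\[
\int_Se(dw_\rho)\le C\int_{B_1}e(dw),\qquad\int_S|w_\rho|^2\le C\int_{B_1}|w|^2 .
\]
If $\epsilon$ is small in terms of $s$, then (\ref{eq:prune}) holds for $w_\rho$ with $h=\delta=s$ and $\Theta=C\epsilon$. Let $H$ be the resulting homotopy, with $Z$ the essential range of $w_\rho$. Continue it by $(2-t/s)w^*$ for $s\le t\le2s$, and by $0$ for $t\ge2s$. Since $|w^*|\le5s$, the continuation has $|\partial_tH|\le5$, and (\ref{eq:e}) applies to it. So the map
\[
v(X):=H\big(X/|X|,\ \big||X|-\rho\big|\big)
\]
equals $w$ on $\partial B_\rho$, vanishes where $||X|-\rho|\ge2s$, and satisfies
\begin{equation}\label{eq:v}
\int_{\R^3}e(dv)\le Cs\int_Se(dw_\rho)+\frac Cs\int_S|w^*|^2\le C\mathcal R .
\end{equation}

All values of $v$ lie within $6s$ of $Z$, because $Z$ contains a point of norm at most $s$. Therefore $z(X):=y_0+r(AX+v(X))$ lies within $Cr$ of $F$. Thus $\Pi(z)$ is a competitor on $B_\rho$. Its deviation $\hat v$ from $\ell$ equals $w$ on $\partial B_\rho$, and
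\[
d\hat v=d\Pi(z)\,dv+(d\Pi(z)-\Id)A .
\]
We have $|d\Pi(z)-d\Pi(y_0)|\le Cr(1+|v|)$. Next, integrate the matrix in (\ref{eq:tangent}) against a fixed test function of integral one, and move the derivative off $w$. This gives
\[
|(\Id-d\Pi(y_0))A|\le Cr+C\|w\|_{L^2(B_1)} .
\]
By (\ref{eq:e}), (\ref{eq:v}) and the Poincar\'e inequality for $v$, it follows that $\int_{B_\rho}e(d\hat v)\le C\mathcal R$.

Let $G$ be as in Lemma \ref{lem:W}, at the point $x_0$. By (\ref{eq:growth}), freezing $x$ at $x_0$ changes the rescaled energies of $u$ and of the competitor by at most $Cr$. Their potential energies differ by at most $Cr\int_{B_\rho}|w-\hat v|\le Cr$. Since $w$ and $\hat v$ have the same boundary values, minimality gives
\[
\int_{B_\rho}G(dw)\le\int_{B_\rho}G(d\hat v)+Cr\le C\mathcal R .
\]
Finally let $\phi:=w$ in $B_\rho$ and $\phi:=v$ outside. By Lemma \ref{lem:W} and (\ref{eq:v}),
\[
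\int_{B_{1/2}}e(dw)\le C\int_{\R^3}G(d\phi)\le C\int_{B_\rho}G(dw)+C\int_{\R^3}e(dv)\le C\mathcal R .\qedhere
\]
\end{proof}

\section{First variation and squash-deformation}

\begin{lem}\label{lem:variation}
If $u$ is a minimizer in $\Omega$ and $\psi\in C_c^\infty(\Omega;\R^k)$, then
\[
\Big|\int_\Omega W_P(x,du):d\Pi(u)\,d\psi\Big|\le C\sup|\psi|\int_{\operatorname{supp}\psi}(1+e(du)).
\]
\end{lem}

\begin{proof}
Consider the vertical deformation $u_t:=\Pi(u+t\psi)$. We have $du_t=Y_t\,du+tY_t\,d\psi$, where $Y_t:=d\Pi(u+t\psi)$ and $|\partial_tY_t|\le C|\psi|$. By part 1 of Lemma \ref{lem:W}, the difference quotients of $W(x,du_t)$ are bounded by a multiple of $1+e(du)$. So we may differentiate under the integral at $t=0$. By the same lemma, the term containing $\partial_tY_t$ is at most $C|\psi|(1+e(du))$. The potential contributes at most $C|\psi|$.
\end{proof}

Let $A_{x,r}$ be the mean of $du$ on $B(x,r)$, and define the \emph{excess}
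\[
\Exc(u;x,r):=\frac1{r^3}\int_{B(x,r)}e(du-A_{x,r})+\sqrt r .
\]
Let $\ell$ be the affine map with gradient $A_{x,r}$ and with the same mean as $u$ on $B(x,r)$. The squash-deformation shears the graph of $\ell$ to the horizontal, dilates by $1/r$, and stretches the fiber by the further factor $1/\lambda$, where $\lambda^2$ is the excess. It takes the graph of $u$ to the graph of $w/\lambda$.

\begin{lem}\label{lem:squash}
Let $u_j$ be minimizers in $\Omega$, and let $B(x_j,r_j)\subset\Omega$. Suppose that the mean gradients $A_j$ satisfy $|A_j|\le L$, and that $\lambda_j^2:=\Exc(u_j;x_j,r_j)\to0$. Let $w_j$ be the deviations just described. Then a subsequence of $w_j/\lambda_j$ converges in $L^2(B_1)$ to a map $\varphi$, and there is an affine map $l$ with
\[
|dl|\le C,\qquad|\varphi(X)-l(X)|\le C|X|^2\quad\text{on }B_{1/2}.
\]
The constant depends on $L$, but not on the sequence.
\end{lem}

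\begin{proof}
Both $w_j$ and $dw_j$ have mean zero, and $r_j\le\lambda_j^4$. The mean $y_j$ of $u_j$ lies within $Cr_j$ of $F$. Along a subsequence, $w_j/\lambda_j\to\varphi$ weakly in $W^{1,2}$ and strongly in $L^2$, with $\int_{B_1}|d\varphi|^2\le1$. We may also assume that $x_j\to x_\infty$, that $A_j\to A$, and that $d\Pi(y_j)$ converges to an orthogonal projection $Q$. By (\ref{eq:tangent}), the map $(\Id-d\Pi(y_j))\,dw_j$ has $L^1$ norm $O(r_j)$. Hence $Q\varphi=\varphi$.

For $x\in B(x_j,r_j)$ and every $P$,
\[
W_P(x,A_j+P)=W_P(x_j,A_j)+W_{PP}(x_j,A_j)P+O\big(r_j+e(P)\big).
\]
On the good set $|P|\le1$ this is Taylor's theorem. On the bad set $|P|>1$, each term is $O(e(P))$ by Lemma \ref{lem:W}. Also $|d\Pi(u_j)-d\Pi(y_j)|\le Cr_j(1+|w_j|)$. Apply Lemma \ref{lem:variation} to $r_j\psi((x-x_j)/r_j)$, with $\psi\in C_c^\infty(B_1;\R^k)$. The constant term integrates to zero, and we obtain
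\[
\int_{B_1}W_{PP}(x_j,A_j)\big[dw_j,\,d\Pi(y_j)\,d\psi\big]=O(\lambda_j^2).
\]
Dividing by $\lambda_j$ and passing to the limit gives $\int_{B_1}W_{PP}(x_\infty,A)[d\varphi,Q\,d\psi]=0$.

For maps into the range of $Q$, this is a system with bounded constant coefficients which satisfies the Legendre--Hadamard condition uniformly. Its interior estimates bound $d\varphi$ and $d^2\varphi$ on $B_{1/2}$. Take $l$ to be the first-order Taylor polynomial of $\varphi$ at $0$.
\end{proof}

\section{Iterative inequality}

\begin{prop}\label{prop:decay}
For every $L$ there are $\beta\in(0,1/2)$ and $\epsilon_0>0$ with the following property. If $u$ is a minimizer in $\Omega$, $B(x,r)\subset\Omega$, $|A_{x,r}|\le L$ and $\Exc(u;x,r)\le\epsilon_0$, then
\[
\Exc(u;x,\beta r)\le\tfrac14\Exc(u;x,r).
\]
\end{prop}

\begin{proof}
The number $\beta$ will be a power of $1/2$, fixed below in terms of $L$. If no $\epsilon_0$ works, there is a sequence as in Lemma \ref{lem:squash} along which the conclusion fails. Pass to the subsequence given there, and set $\tilde w_j:=w_j-\lambda_jl$. This is the deviation of $u_j$ from an affine map whose gradient has norm at most $L+1$ for large $j$. Put
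\[
m(\rho):=\limsup_{j\to\infty}\frac1{\lambda_j^2\rho^3}\int_{B_\rho}e(d\tilde w_j).
\]
By (\ref{eq:e}), $m(1/2)\le C$.

Fix $\rho\le1/2$ and $s\le1/10$. For large $j$, Lemma \ref{lem:comparison} applies on $B(x_j,\rho r_j)$, where the deviation is $\tilde w_j(\rho X)/\rho$. Since $r_j/\lambda_j^2\to0$, Lemma \ref{lem:squash} gives
\[
m(\rho/2)\le C_2\,s\,m(\rho)+C_2\,\rho^2/s ,
\]
with $C_2$ independent of $s$ and $\rho$. Choose $s$ with $C_2s\le1/8$. By induction, $m(2^{-i})\le C4^{-i}$ for all $i\ge1$.

By (\ref{eq:e}) and Jensen's inequality, subtracting from $d\tilde w_j$ its mean on $B_\beta$ increases $\int_{B_\beta}e(d\tilde w_j)$ by at most a constant factor, for large $j$. Hence
\[
\limsup_{j\to\infty}\lambda_j^{-2}\Exc(u_j;x_j,\beta r_j)\le C\beta^2+\sqrt\beta ,
\]
where $C$ is independent of $\beta$ and of the sequence. If $\beta$ is chosen so that the right side is less than $1/4$, this is a contradiction.
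\end{proof}

\begin{prop}\label{prop:regular}
For every $L$ there is an $\epsilon_1>0$ with the following property. If $u$ is a minimizer in $\Omega$, $\overline{B(x,r)}\subset\Omega$, $|A_{x,r}|<L$ and $\Exc(u;x,r)<\epsilon_1$, then $u$ is $C^\infty$ near $x$. It is real-analytic near $x$ if $W$, $V$ and $F$ are.
\end{prop}

\begin{proof}
The hypotheses also hold at all points $x'$ near $x$. Take $\beta$ and $\epsilon_0$ from Proposition \ref{prop:decay}, for the bound $L+1$. For every radius $\rho\le r$,
\[
|A_{x',\beta\rho}-A_{x',\rho}|\le C\beta^{-3/2}\Exc(u;x',\rho)^{1/2}.
\]
If $\epsilon_1$ is small, induction therefore gives $|A_{x',\beta^ir}|\le L+1$ and $\Exc(u;x',\beta^ir)\le4^{-i}\epsilon_1$ for all $i$. By Campanato's criterion, $du$ is H\"older continuous near $x$.

In a chart of $F$, the map $u$ is now a weak solution, with H\"older continuous gradient, of the Euler--Lagrange system of a smooth integrand which satisfies the strict Legendre--Hadamard condition. Such solutions are smooth, and are analytic when the integrand is \cite[Chapter 6]{Morrey}.
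\end{proof}

\begin{cor}\label{cor:ae}
For every admissible integrand, a minimizer of (\ref{eq:local}) is smooth on an open subset of $\Omega$ of full measure. In particular, part 1 of Theorem \ref{thm:main} holds.
\end{cor}

\begin{proof}
The minors of $du$ which occur in $e$ belong to $L^2$. Let $x$ be an $L^2$ Lebesgue point of all of them. Each minor of $du-du(x)$ occurring in $e$ is a linear combination of the differences between these minors and their values at $x$. So $r^{-3}\int_{B(x,r)}e(du-du(x))\to0$, and $A_{x,r}\to du(x)$. By (\ref{eq:e}), $\Exc(u;x,r)\to0$, and Proposition \ref{prop:regular} applies at $x$.
\end{proof}

\section{Solitons}

We use two known facts about maps on $\R^3$ with $du$ and $\Lambda^2du$ in $L^2$. If $u$ takes values in $S^3$, and $\omega_3$ is the volume form of total mass one, then the degree $\int u^*\omega_3$ is an integer \cite{EsM}. If $u$ takes values in $S^2$, and $\omega_2$ is the area form of total mass one, then $u^*\omega_2$ is closed, and the Hopf invariant $\int\eta\wedge u^*\omega_2$ is an integer \cite{LY,HLY}. Here $\eta$ is the Coulomb potential of $u^*\omega_2$. The next proposition completes the proof of Theorem \ref{thm:main}.

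\begin{prop}
Let $u$ be as in part 3 of Theorem \ref{thm:main}. There is an $r_0>0$ such that $u$ is a minimizer in every ball of radius $r_0$. The map $u$ is smooth outside a compact set of measure zero, and is real-analytic there if $V$ is.
\end{prop}

\begin{proof}
Let $B$ be a ball of radius $r_0$. Suppose that $v$ agrees with $u$ outside a compact subset of $B$ and has less energy. Then
\begin{equation}\label{eq:smallball}
\int_B\big(e(du)+e(dv)\big)\le C\int_B\big(1+e(du)\big),
\end{equation}
and the right side tends to $0$ with $r_0$, uniformly in $B$.

If $F=S^3$, the inequality $|\Lambda^3P|\le|P|\,|\Lambda^2P|$ shows that the degrees of $u$ and $v$ differ by at most a constant times (\ref{eq:smallball}). If $F=S^2$, then $u^*\omega_2\in L^1\cap L^2\subset L^{3/2}$. The Hopf invariant is a bounded quadratic form on $L^{3/2}$, since $\|\eta\|_3\le C\|u^*\omega_2\|_{3/2}$. By (\ref{eq:smallball}), $v^*\omega_2-u^*\omega_2$ is small in $L^{3/2}$. In either case, for small $r_0$ the invariants of $u$ and $v$ are integers at distance less than $1$, and so are equal. This contradicts the minimality of $u$.

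By Corollary \ref{cor:ae}, the singular set of $u$ is closed and has measure zero. Since $\cF$ is translation invariant, the constant $\epsilon_1$ of Proposition \ref{prop:regular} for $L=1$ is the same in all balls of radius $r_0$. Fix $r<r_0$ with $\sqrt r<\epsilon_1$. As $|x|\to\infty$ we have $\int_{B(x,r)}e(du)\to0$, so that $A_{x,r}\to0$ and $\Exc(u;x,r)\to\sqrt r$. Hence the singular set is bounded. Analyticity on its complement also follows from Proposition \ref{prop:regular}.
\end{proof}

\end{document}
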